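\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Simple zeros of newforms]{Simple zeros of newforms and the ramification of modular parametrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $100\%$ of the elliptic curves $E$ over $\Q$, ordered by height, almost all of the ramification of the modular parametrization $X_0(N)\to E$ comes from points of ramification index two. Similarly, almost all zeros in the upper half-plane of almost all newforms are simple, both in the weight aspect and in the prime level aspect. We also obtain a bound that allows no exceptional forms: for every newform of odd squarefree level and weight $k$, at least $1/14-O(1/k)$ of the zeros are distinct. As an application of the method, we show that two typical newforms have a negligible proportion of their zeros in common.
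\end{abstract}

\maketitle

\section{Introduction}

The zeros of the Eisenstein series of level one are well understood. Rankin and Swinnerton-Dyer \cite{RSD} showed that in the standard fundamental domain they lie on the unit circle, and their proof shows that the non-elliptic ones are simple. Cusp forms behave differently. By the work of Rudnick \cite{Ru} and of Holowinsky and Soundararajan \cite{HS}, the zeros of Hecke cusp forms of level one equidistribute as the weight $k$ grows. This gives the bound $o(k)$ for each multiplicity, but it is compatible with every zero being multiple. Ghosh and Sarnak \cite{GS}, Matom\"aki \cite{Ma}, and Lester, Matom\"aki and Radziwi\l\l\ \cite{LMR} located individual zeros by means of sign changes. These arguments take place high in the cusp, in a region that holds $O(\sqrt k)$ of the roughly $k/12$ zeros.

In weight two the question has a geometric meaning. Let $E/\Q$ be an elliptic curve of conductor $N$, and let $\varphi_E:X_0(N)\to E$ be a modular parametrization. Away from the cusps and the elliptic points, a zero of order $m$ of the newform of $E$ is a point where $\varphi_E$ has ramification index $m+1$. Mazur and Swinnerton-Dyer \cite{MSD} began the study of these points and related them to the analytic rank, and Delaunay \cite{De} investigated them numerically. The ramification at the cusps was determined by Corbett and Saha \cite{CS}, following work of Brunault \cite{Br}. However, the cusps carry a vanishing proportion of the total. We know of no result in the literature that gives a positive proportion of simple, or even distinct, zeros in either setting.

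Let $f(z)=\sum_{n\geq1}a(n)q^n$, with $q=e^{2\pi iz}$, be a normalized cuspidal newform of weight $k\geq2$, level $N$ and character $\chi$. Write $a(n)=\lambda(n)n^{(k-1)/2}$, $Y=\Gamma_0(N)\backslash\HH$ and $\mu=[\mathrm{SL}_2(\Z):\Gamma_0(N)]/12$. For a finitely supported function $d$ on $Y$ put
$$\deg d=\sum_{x\in Y}\frac{d(x)}{e_x},$$
where $e_x\in\{1,2,3\}$ is the order of the stabilizer of $x$ in $\Gamma_0(N)/\{\pm1\}$. Let $m_f(x)$ be the order of vanishing of $f$ at a point of $\HH$ above $x$. The numbers of zeros, of distinct zeros and of simple zeros are
$$Z(f)=\deg m_f,\qquad Z_d(f)=\deg\mathbf 1_{m_f\geq1},\qquad Z_s(f)=\deg \mathbf 1_{m_f=1}.$$
We measure the multiple zeros by
$$\Delta_j(f)=\deg\max(m_f-j,0).$$
Since $m\leq2(m-1)$ for $m\geq 2$, we have
\begin{equation}\label{Eq:Simple}
Z_s(f)\geq Z(f)-2\Delta_1(f).
\end{equation}
By the valence formula, $k\mu-Z(f)$ is the sum of the orders of $f$ at the cusps. When $N$ is squarefree, the Atkin--Lehner operators permute the cusps transitively and send $f$ to multiples of newforms \cite{AL}. In that case
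\begin{equation}\label{Eq:Valence}
Z(f)=k\mu-2^{\omega(N)}\geq(k-12)\mu,
\end{equation}
where $\omega(N)$ is the number of prime factors of $N$.

\subsection{Simple and distinct zeros}
Write each elliptic curve over $\Q$ as $y^2=x^3+A_4x+A_6$, with integers $A_4,A_6$ such that no prime satisfies both $p^4\mid A_4$ and $p^6\mid A_6$. We order the curves by the height $\max(4|A_4|^3,27A_6^2)$. If $g_N$ is the genus of $X_0(N)$, then the ramification divisor of $\varphi_E$ has degree $2g_N-2$. Our first theorem says that this divisor is usually almost reduced.

\begin{thm}\label{Thm:Elliptic}
Let $\eps>0$. For $100\%$ of the elliptic curves $E/\Q$, the map $\varphi_E$ has ramification index exactly two at $(1-\eps)(2g_N-2)$ or more points of $X_0(N)$.
\end{thm}

Let $\mc H_k(N)$ be the set of newforms of even weight $k$, level $N$ and trivial character.

\begin{thm}\label{Thm:Newforms}
Let $\eps>0$. Suppose that $k+N\to\infty$, where $N$ is either a fixed squarefree integer or runs over primes. Then all but $o(|\mc H_k(N)|)$ of the forms $f\in\mc H_k(N)$ satisfy
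\begin{equation}\label{Eq:AlmostAll}
Z_s(f)\geq(1-\eps)Z(f).
\end{equation}
Moreover, consider any sequence of newforms of fixed squarefree level $N$ along which $k\to\infty$ and $\log|\lambda(p)|=o(k)$ for each prime $p\nmid N$. Then \eqref{Eq:AlmostAll} holds for all but finitely many of its terms.
\end{thm}

The next result has a weaker conclusion, but it applies to each individual form.

\begin{thm}\label{Thm:Every}
Every newform of odd level satisfies $\Delta_2(f)\leq\frac67(k+2)\mu$. If the level is also squarefree, then
$$Z_d(f)\geq\frac{(k-96)\mu}{14}.$$
Furthermore, for every newform of any level $N$ and every $j\geq3$ we have
$$\Delta_j(f)\ll_N\frac{k+j}{\log\log j}.$$
\end{thm}

\begin{rem}
We are not able to remove the exceptional sets in Theorems \ref{Thm:Elliptic} and \ref{Thm:Newforms}, and we obtain no rate of convergence. The exceptions arise at a single step, where we must show that an auxiliary modular form is not identically zero.
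\end{rem}

We now describe the method. The forms $f((uz+b)/c)$ with $uc\mid M$ each carry a copy of the zeros of $f$. If $M$ is squarefree there are $S=\prod_{p\mid M}(p+2)$ of them, while the Hecke relations confine them to a space of dimension $D=\prod_{p\mid M}(p+1)$. Since $\sum1/p$ diverges, $D/S$ can be made arbitrarily small. A multiple zero of one of these forms is a linear condition of codimension two on the values of the forms and their derivatives. We show that the resulting $S$ subspaces lie on a hypersurface of degree $O(\sqrt{DS})$. This produces a modular form of weight $O(k\sqrt{DS})$ that vanishes on $S$ copies of the multiple zeros of $f$. If it vanishes identically, then for a positive proportion of the primes $p$ the coefficient $a(p)$ is determined by the preceding coefficients, and this is rare in a family.

Auxiliary polynomials in functions and their derivatives are a classical tool for bounding multiplicities; see for instance Vojta \cite{Vj}. For Theorem \ref{Thm:Every} we use the Wronskian, as in the $abc$ theorems for function fields of Brownawell and Masser \cite{BM} and Voloch \cite{Vo}. The observation that an algebraic identity forces recursions on the coefficients of a multiplicative power series appears in work of Larsen \cite{La}.

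\subsection{Application to common zeros of two newforms}
Duke \cite{Du} and Ghate \cite{Gh} determined when a product of two eigenforms of level one is an eigenform. Beyerl, James and Xue \cite{BJX} studied the more general question of when one eigenform divides another. We show that the greatest common divisor of two newforms is typically small. This may be compared with the bound of Bugeaud, Corvaja and Zannier \cite{BCZ} for $\gcd(a^n-1,b^n-1)$.

\begin{thm}\label{Thm:Common}
Let $\eps>0$, let $k$ and $N$ be as in Theorem \ref{Thm:Newforms}, and let $\ell\geq k$ be even. Then all but a proportion $o(1)$ of the pairs $(f,h)\in\mc H_k(N)\times\mc H_\ell(N)$ satisfy
$$\deg\min(m_f,m_h)\leq\eps\,\ell\mu.$$
\end{thm}

\section{Inequalities for the multiplicities of the zeros of a newform}

\subsection{Hypersurfaces through subspaces of codimension two}
In a fixed dimension $r$, counting parameters puts $S$ subspaces of codimension two on a hypersurface of degree $O_r(\sqrt S)$; see \cite{GK} for lines in three-space. We need a good dependence on $r$. We obtain it by bounding the \emph{relative} loss caused by each new condition, in the spirit of the local lemma for subspaces in \cite{AKS}.

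\begin{pro}\label{Pro:Hypersurface}
Let $R$ be a polynomial ring over $\C$ in $r$ variables, and let $S\geq r$. For $1\leq g\leq S$ let $X_g,Y_g\in R$ be two linearly independent linear forms. Then $\bigcap_g(X_g,Y_g)$ contains a non-zero homogeneous polynomial of degree at most $5\sqrt{rS}$.
\end{pro}

\begin{proof}
For a graded space $I=\bigoplus I_d$ put $H_I(s)=\sum_d(\dim I_d)s^d$, where $0<s<1$. Let $I\subset R$ be a homogeneous ideal, and let $I'$ and $I''$ be its images in $R/(X_g)$ and $R/(X_g,Y_g)$. Multiplication by $X_g$ is injective on $I$, and $I'$ is a quotient of $I/X_gI$. Hence $H_{I'}(s)\leq(1-s)H_I(s)$. The ring $R/(X_g)$ is a domain in which $Y_g\neq0$, so the same argument gives $H_{I''}(s)\leq(1-s)H_{I'}(s)$. Therefore
$$H_{I\cap(X_g,Y_g)}(s)=H_I(s)-H_{I''}(s)\geq\big(1-(1-s)^2\big)H_I(s).$$
Let $\mathfrak a=\bigcap_g(X_g,Y_g)$ and $\delta=\frac14\sqrt{r/S}\leq\frac14$. We start from $H_R(s)=(1-s)^{-r}$ and apply the last inequality $S$ times with $s=1-2\delta$. This gives
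$$H_{\mathfrak a}(1-2\delta)\geq(1-4\delta^2)^S(2\delta)^{-r}.$$
On the other hand, if $d_0$ is the least degree of a non-zero homogeneous element of $\mathfrak a$, then
$$H_{\mathfrak a}(1-2\delta)\leq\Big(\frac{1-2\delta}{1-\delta}\Big)^{d_0}H_R(1-\delta)\leq e^{-\delta d_0}\delta^{-r}.$$
Since $-\log(1-4\delta^2)\leq16\delta^2/3$, the two bounds yield
$$d_0\leq\frac{r\log2}{\delta}+\frac{16}{3}S\delta=\Big(4\log2+\frac43\Big)\sqrt{rS}<5\sqrt{rS}.\qedhere$$
\end{proof}

\subsection{The Hecke translates}
For a squarefree integer $M$ put
$$D=\prod_{p\mid M}(p+1),\qquad S=\prod_{p\mid M}(p+2),\qquad B=\prod_{p\mid M}\Big(p+2-\frac1p\Big).$$
Note that
\begin{equation}\label{Eq:BS}
\frac BS\geq1-\sum_{n\geq2}\frac1{n(n+2)}=\frac7{12}.
\end{equation}
In the rest of this section we assume that $(M,N)=1$.

We view $f$ as a function of pairs $(L,\phi)$, where $L\subset\C$ is a lattice and $\phi:L\to\Z/N\Z$ is a surjective homomorphism. Namely, $f(L,\phi)=\omega_2^{-k}f(\omega_1/\omega_2)$ for any basis with $\omega_1/\omega_2\in\HH$, $\phi(\omega_1)=1$ and $\phi(\omega_2)=0$. For $p\nmid N$ the Hecke relation reads
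\begin{equation}\label{Eq:Hecke}
\sum_{[L:L']=p}f(L',\phi|_{L'})=p^{1-k}a(p)f(L,\phi).
\end{equation}
The points of $Y$ are the homothety classes of the pairs $(L,\ker\phi)$.

Let $\mc S_p$ be the set consisting of the $p+1$ sublattices of index $p$ in $L$ and of $L$ itself. We denote this last element by $0$. Put $\mc S=\prod_{p\mid M}\mc S_p$, so that $|\mc S|=S$. For $g\in\mc S$ let $L_g$ be the intersection of the components of $g$. If $x\in Y$ is the class of $(L,\ker\phi)$, we write $x_g$ for the class of $(L_g,L_g\cap\ker\phi)$.

Now take $L=\Z z+\Z$ with $\phi(z)=1$ and $\phi(1)=0$. Then $L_g=\Z(uz+b)+\Z c$ with $uc\mid M$ and $0\leq b<c$, and we define
$$f_g(z):=f(L_g,\phi|_{L_g})=\chi(u)c^{-k}f\Big(\frac{uz+b}{c}\Big).$$
This is a modular form of weight $k$ on $\Gamma(NM)$, and $\ord_zf_g=m_f(x_g)$.

Let $V_p$ be the vector space with generators $v_\alpha$, for $\alpha\in\mc S_p$, and the single relation
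\begin{equation}\label{Eq:Relation}
\sum_{\alpha\neq0}v_\alpha=p^{1-k}a(p)v_0.
\end{equation}
Put $V=\bigotimes_{p\mid M}V_p$ and $v_g=\bigotimes_p v_{g_p}$. Then $\dim V=D$, and by \eqref{Eq:Hecke} there is a linear map from $V$ onto the span of the $f_g$ that sends $v_g$ to $f_g$. We call $J\subset\mc S$ \emph{independent} if the vectors $v_g$ with $g\in J$ are linearly independent.

For $t=u/c$ with $uc\mid M$, and for $r\in(\Z/c\Z)^\times$, define
\begin{equation}\label{Eq:Series}
F_{t,r}=\sum_{n\equiv r\ (\mathrm{mod}\ c)}a(n)q^{tn}.
\end{equation}
The number of pairs $(t,r)$ is $\prod_{p\mid M}\big((p-1)+1+1\big)=D$.

\begin{lem}\label{Lem:Basis}
The series $F_{t,r}$ form a basis of the span of the $f_g$. In particular, the map $v_g\mapsto f_g$ is injective on $V$.
\end{lem}

\begin{proof}
We have $F_{t,r}=c^{-1}\sum_b e^{-2\pi irb/c}f((uz+b)/c)$, so it is enough to prove linear independence. The exponents occurring in $F_{t,r}$ have exact denominator $c$, so we may fix $c$. For a character $\psi$ modulo $c$ put $f_\psi=\sum\psi(n)a(n)q^n$. After replacing $z$ by $cz$, we must show that the forms $f_\psi(uz)$ with $u\mid M/c$ are linearly independent.

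For $p\nmid NM$ these forms are eigenfunctions of $T_p$ with eigenvalue $\psi(p)a(p)$. Different characters $\psi$ give different systems of eigenvalues. Indeed, the twist of $f$ by a primitive character of conductor $c'>1$ prime to $N$ is a newform of level $Nc'^2$ \cite{AL}, so by strong multiplicity one its eigenvalues differ from those of $f$ at infinitely many primes. Finally, for fixed $\psi$ the forms $f_\psi(uz)$ have distinct leading terms $q^u$.
\end{proof}

\subsection{Counting the zeros of the translates}
Several translates may vanish at the same point, and then we can only use an independent subset of them. We show that the resulting loss is bounded by the factor $B/S$. In the next lemma, $x_\alpha$ is defined as above with $M=p$.

\begin{lem}\label{Lem:Tree}
Let $p\nmid N$, and let $d\geq0$ be a finitely supported function on $Y$. Then, as functions of $x$,
$$\deg\sum_{\alpha\neq0}d(x_\alpha)=(p+1)\deg d\qquad\text{and}\qquad\deg\min_{\alpha\neq0}d(x_\alpha)\leq\frac1p\deg d.$$
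\end{lem}

\begin{proof}
Call a pair $(x,\alpha)$ with $\alpha\neq0$ an edge. The reverse of the edge $L\supset L'$ is $L'\supset pL$, which leads from $x_\alpha$ back to $x$. For a finitely supported function $\Theta$ on homothety classes of edges, $\deg\sum_{\alpha\neq0}\Theta(x,\alpha)$ is the sum of $\Theta$ over these classes, each weighted by the inverse of the order of its automorphism group modulo $\pm1$. An edge and its reverse have the same automorphisms, so this sum is invariant under reversal. This proves the first assertion.

We next construct a function $\theta$ on edges, with values in $[0,1]$, such that the values on an edge and on its reverse add up to $1$, and $\sum_{\alpha\neq0}\theta(x,\alpha)\leq1$ for all $x$.

Suppose first that $L$ has no complex multiplication. A path without backtracking leads to a sublattice with non-trivial cyclic quotient, which cannot be homothetic to $L$. Hence the connected component of $x$ is a tree. We choose a root, and put $\theta=1$ on the edges pointing towards it and $\theta=0$ on the others.

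Suppose now that the multiplier ring of $L$ is a quadratic order of conductor $\mathfrak c$. We use the following standard facts (see \cite[Chapter 4]{Ko}). If $p\mid\mathfrak c$, then one sublattice of index $p$ has conductor $\mathfrak c/p$ and the others have conductor $p\mathfrak c$. If $p\nmid\mathfrak c$, then at most two have conductor $\mathfrak c$ and the others have conductor $p\mathfrak c$. We put $\theta=1$, $\frac12$ or $0$ according as the conductor decreases, stays the same or increases along the edge.

Since $\sum_{\alpha\neq0}(1-\theta(x,\alpha))\geq p$, we have
$$p\min_{\alpha\neq0}d(x_\alpha)\leq\sum_{\alpha\neq0}\big(1-\theta(x,\alpha)\big)d(x_\alpha).$$
By reversal, the right side has the same degree as $d(x)\sum_{\alpha\neq0}\theta(x,\alpha)$, and this function is at most $d(x)$.
\end{proof}

\begin{pro}\label{Pro:Count}
Let $d:Y\to\Z_{\geq0}$ be finitely supported, and let $\Phi\neq0$ be a holomorphic modular form of weight $w$ on $\Gamma(NM)$. Suppose that for every $z\in\HH$, with image $x\in Y$, and every independent set $J\subset\mc S$ we have
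$$\ord_z\Phi\geq\sum_{g\in J}d(x_g).$$
Then $B\deg d\leq w\mu$.
\end{pro}

\begin{proof}
For a finite set $\mc Z\subset Y$ let $\rho_{M,\mc Z}(x)$ be the dimension of the span of those $v_g$ for which $x_g\in\mc Z$. This depends only on $x$, because \eqref{Eq:Relation} is symmetric in the sublattices of index $p$. We claim that
\begin{equation}\label{Eq:Rank}
\deg\rho_{M,\mc Z}\geq B\deg\mathbf 1_{\mc Z}.
\end{equation}
This is clear for $M=1$. Let $M=M'p$, and write $g=(g',\alpha)$ with $\alpha\in\mc S_p$. Let $W_\alpha$ be the span of those $v_{g'}$ for which $x_{(g',\alpha)}\in\mc Z$. Then $\dim W_\alpha=\rho_{M',\mc Z}(x_\alpha)$, and $\rho_{M,\mc Z}(x)$ is the rank of the map
$$\bigoplus_{\alpha\in\mc S_p} W_\alpha\longrightarrow V,\qquad(w_\alpha)\longmapsto\sum_\alpha w_\alpha\otimes v_\alpha.$$
By \eqref{Eq:Relation}, in any element of the kernel the components $w_\alpha$ with $\alpha\neq0$ are all equal, and they determine $w_0$. Thus
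$$\rho_{M,\mc Z}(x)\geq\rho_{M',\mc Z}(x)+\sum_{\alpha\neq0}\rho_{M',\mc Z}(x_\alpha)-\min_{\alpha\neq0}\rho_{M',\mc Z}(x_\alpha).$$
Lemma \ref{Lem:Tree} now gives $\deg\rho_{M,\mc Z}\geq(p+2-1/p)\deg\rho_{M',\mc Z}$, and \eqref{Eq:Rank} follows by induction.

Put $\mc Z_i=\{x:d(x)\geq i\}$ for $i\geq1$. For a given $z$ the sets $\{g:x_g\in\mc Z_i\}$ are nested. Hence there is an independent set $J$ that meets each of them in a maximal independent subset. For this $J$ the hypothesis gives $\ord_z\Phi\geq\sum_i\rho_{M,\mc Z_i}(x)$. We sum over $\Gamma(NM)\backslash\HH$, apply the valence formula to $\Phi$, and divide by the degree of the covering of $Y$. Together with \eqref{Eq:Rank} this gives
$$w\mu\geq\sum_i\deg\rho_{M,\mc Z_i}\geq B\deg d.\qedhere$$
\end{proof}

\subsection{The auxiliary form}
Let $E_2=1-24\sum\sigma_1(n)q^n$ and $\vartheta_k=q\frac{d}{dq}-\frac k{12}E_2$. On any congruence subgroup, $\vartheta_k$ sends holomorphic modular forms of weight $k$ to holomorphic modular forms of weight $k+2$.

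The series \eqref{Eq:Series} make sense for any sequence $a(n)$ in a field $K$ of characteristic zero, and $\vartheta_k$ makes sense for any $k\in K$. We call $(a,k)$ \emph{$M$-degenerate} if the $2D$ series $F_{t,r}$ and $\vartheta_kF_{t,r}$ satisfy a non-trivial polynomial relation over $K$ of degree at most $5\sqrt{2DS}$. We use the same word for a newform with these coefficients and this weight.

\begin{pro}\label{Pro:Main}
If $S\geq2D$ and $f$ is not $M$-degenerate, then
$$\Delta_1(f)\leq13\sqrt{D/S}\,(k+2)\mu.$$
\end{pro}

\begin{proof}
We apply Proposition \ref{Pro:Hypersurface} to $R=\mathrm{Sym}(V\oplus V)$, with $r=2D$, $X_g=(v_g,0)$ and $Y_g=(0,v_g)$. The ideal $\bigcap_g(X_g,Y_g)$ is bihomogeneous, so it contains a bihomogeneous polynomial $P\neq0$ of total degree at most $5\sqrt{2DS}$. The substitution $X_g\mapsto f_g$, $Y_g\mapsto\vartheta_kf_g$ turns $P$ into a modular form $\Phi$ on $\Gamma(NM)$ of weight at most $5\sqrt{2DS}\,(k+2)$. By Lemma \ref{Lem:Basis} and our hypothesis, $\Phi\neq0$.

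If $J$ is independent, then the forms $X_g,Y_g$ with $g\in J$ are part of a system of coordinates. Hence
$$P\in\bigcap_{g\in J}(X_g,Y_g)=\prod_{g\in J}(X_g,Y_g).$$
Both $f_g$ and $\vartheta_kf_g$ vanish at $z$ to order at least $\max(m_f(x_g)-1,0)$. So Proposition \ref{Pro:Count} applies with $d=\max(m_f-1,0)$. The result follows from \eqref{Eq:BS}, since $5\sqrt2\cdot\frac{12}7<13$.
\end{proof}

\section{Proofs of Theorems \ref{Thm:Elliptic}, \ref{Thm:Newforms} and \ref{Thm:Every}}

To apply Proposition \ref{Pro:Main} we need to know that degenerate sequences are rare. This will follow from the next lemma.

\begin{lem}\label{Lem:Recursion}
Let $a(n)$ be a multiplicative sequence in a field $K$ of characteristic zero, and suppose that $(a,k)$ is $M$-degenerate. Then there is a reduced residue class $\mc A$ such that
$$a(p)=U_p\big(a(1),\dots,a(p-1)\big)$$
for all large primes $p\in\mc A$. Here the $U_p$ are polynomials whose coefficients all lie in one finitely generated subfield $K_0$ of $K$. The class $\mc A$ and the whole family $(U_p)$ are determined by a finite list of integers and elements of $K$.
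\end{lem}

\begin{proof}
Let $\mathbf F$ be the tuple of the $2D$ series, and let $P\neq0$ be a polynomial of least total degree with $P(\mathbf F)=0$. Among the pairs $(t,r)$ such that $P$ involves the variable of $F_{t,r}$ or that of $\vartheta_kF_{t,r}$, choose one with $t=u/c$ minimal. Let $\Psi_0$ and $\Psi_1$ be the partial derivatives of $P$ in these two variables, evaluated at $\mathbf F$. By the minimality of the degree they are not both zero. Let $s$ be the least exponent that occurs in $\Psi_0-\frac k{12}E_2\Psi_1$ or in $\Psi_1$, and let $\beta_0,\beta_1$ be the coefficients of $q^s$ in these two series. Thus $(\beta_0,\beta_1)\neq(0,0)$.

Fix an integer $H>s/t$. Choose distinct primes $\pi_h,\pi_h'>H$ for $1\leq h\leq H$, none of which divides $M$. Let $\mc A$ be the reduced class defined by
$$p\equiv r\pmod c,\qquad p\equiv-h\pmod{\pi_h\pi'_h}\quad(1\leq h\leq H).$$
If $p\in\mc A$ is large, then each of $p+1,\dots,p+H$ is a product of two coprime integers smaller than $p$. Hence $a(p+1),\dots,a(p+H)$ are products of terms $a(n)$ with $n<p$.

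Write $\mathbf F=\mathbf F^\flat+\mathbf F^\sharp$, where $\mathbf F^\flat$ is formed from the terms $a(n)$ with $n\leq p+H$ and $n\neq p$. For large primes $p\in\mc A$ we have
\begin{align*}
F^\sharp_{t,r}&=a(p)q^{tp}+O(q^{t(p+H)}),\\
\vartheta_kF^\sharp_{t,r}&=a(p)\Big(tp-\frac k{12}E_2\Big)q^{tp}+O(q^{t(p+H)}).
\end{align*}
Every other component of $\mathbf F^\sharp$ that occurs in $P$ is $O(q^{t(p+H)})$. Indeed, it has either the same $t$ and a different residue class, or a larger value of $t$. We expand $P(\mathbf F-\mathbf F^\sharp)$ by Taylor's formula at $\mathbf F$. The terms of order at least two are $O(q^{2tp})$, so
$$P(\mathbf F^\flat)=-a(p)q^{tp}\Big(\Psi_0-\frac k{12}E_2\Psi_1+tp\,\Psi_1\Big)+O(q^{t(p+H)}).$$
The coefficient of $q^{tp+s}$ on the right is $-a(p)(\beta_0+tp\beta_1)$, and $\beta_0+tp\beta_1\neq0$ for large $p$. The same coefficient on the left is a polynomial in $a(1),\dots,a(p-1)$. This defines $U_p$. We may take for $K_0$ the field generated by $k,\beta_0,\beta_1$ and the coefficients of $P$.
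\end{proof}

\subsection{Proof of Theorem \ref{Thm:Elliptic}}
Let $\Omega_p$ be the finite set of possible Euler factors at $p$ of an elliptic curve. The Euler factor is a locally constant function of $(A_4,A_6)\in\Z_p^2$ outside the null set where the discriminant vanishes. Let $\nu_p$ be its distribution under Haar measure, conditioned on the complement of $p^4\Z_p\times p^6\Z_p$. By the Chinese remainder theorem and the convergence of $\sum p^{-10}$, the Euler factors at any finite set of primes have joint limiting distribution $\prod\nu_p$ when the curves are ordered by height.

For large $p$, no value of $a(p)$ has probability greater than $1/2$. Indeed, twisting by a non-square unit preserves the measure and changes the sign of $a(p)$, which deals with the non-zero values. The value $0$ requires additive or supersingular reduction. As there are at most $p/12+2$ supersingular $j$-invariants, this has probability at most $1/12+O(1/p)$.

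Each point of $\Omega=\prod_p\Omega_p$ defines a multiplicative sequence of integers. Let $\mc D_M\subset\Omega$ be the set of points for which this sequence is $M$-degenerate with $k=2$. Degeneracy means that the columns of a certain rational matrix are linearly dependent. This matrix has a column for each of finitely many monomials and a row for each power of $q^{1/M}$. In particular, degeneracy over $\C$ is the same as degeneracy over $\Q$.

By Lemma \ref{Lem:Recursion} with $K=\Q$, the set $\mc D_M$ is covered by countably many events. In each of them, for infinitely many specified primes $p$, the value $a(p)$ is a specified function of the Euler factors at smaller primes. For large $p$ each such condition has conditional probability at most $1/2$. Hence $\mc D_M$ is a null set for $\prod_p\nu_p$.

Let $\mc D_{M,T}$ be the set of points for which the columns are dependent after restriction to the first $T$ rows. It depends on finitely many primes, and it decreases to $\mc D_M$ as $T\to\infty$. Its measure therefore tends to $0$. We conclude that, for each $M$, the curves whose newform is $M$-degenerate have density zero.

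Now fix $\eta>0$. For a parameter $y$ let $M(E)$ be the product of the primes $p\leq y$ that do not divide the conductor $N$ of $E$. Bad reduction at $p$ has probability $O(1/p)$. By Markov's inequality, $\sum_{p\leq y,\,p\mid N}1/p\ll1/\eta$ outside a set of curves of density at most $\eta$, uniformly in $y$. Since
$$\frac DS\leq\exp\Big(-\sum_{p\mid M}\frac1{p+2}\Big),$$
we can choose $y$ so that $D/S\leq\min(\frac12,(\eps/200)^2)$ for $M=M(E)$ and all the remaining curves. There are only finitely many possibilities for $M(E)$. Proposition \ref{Pro:Main} therefore shows that the newform $f$ of $E$ satisfies $\Delta_1(f)\leq\eps\mu/3$ outside a set of curves of upper density at most $\eta$.

The curve $X_0(N)$ has $O(N^{2/3})$ cusps and elliptic points, so $2g_N-2=(2+o(1))\mu$ as $N\to\infty$. Corbett and Saha \cite{CS} proved that the ramification index of $\varphi_E$ at any cusp divides $24$. This index is the order of $f$ at the cusp, so $Z(f)=(2+o(1))\mu$ as well. By \eqref{Eq:Simple}, $f$ has at least $(2-2\eps/3-o(1))\mu$ simple non-elliptic zeros, and $\varphi_E$ has ramification index two at each of them. Only finitely many curves have a given conductor, and $\eta$ is arbitrary, so the theorem follows. \qed

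\subsection{Proof of Theorem \ref{Thm:Newforms}}\label{Sec:Generic}
Call a sequence of newforms $f_i$, with coefficients $a_i(n)$, \emph{generic} if there is a set $\mc P$ containing all but finitely many primes with the following two properties. Each $p\in\mc P$ divides the level of only finitely many $f_i$. Each non-zero polynomial $Q$ over $\Q$ in variables indexed by $\mc P$ satisfies $Q\big((a_i(p))_{p}\big)\neq0$ for all large $i$.

\begin{lem}\label{Lem:Generic}
Along a generic sequence we have $\Delta_1(f)=o(k\mu)$.
\end{lem}

\begin{proof}
Let $M$ be a product of distinct primes of $\mc P$. Since $D/S$ can be made arbitrarily small, by Proposition \ref{Pro:Main} it suffices to show that only finitely many $f_i$ are $M$-degenerate.

Suppose otherwise. Take a non-principal ultrafilter on the set of degenerate indices, and let $K$ be the corresponding ultrapower of $\C$. The coefficients and the weights of the $f_i$ define a multiplicative sequence $a(n)\in K$ and an element $k\in K$. As the degrees of the relations are bounded, $(a,k)$ is $M$-degenerate over $K$. By genericity, the $a(p)$ with $p\in\mc P$ are algebraically independent over $\Q$.

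Let $K_0$ and $\mc A$ be given by Lemma \ref{Lem:Recursion}, and put $K_n=K_0(a(1),\dots,a(n))$. The transcendence degree of $K_X$ over $\Q$ is at least $\pi(X)-O(1)$. On the other hand, it increases by at most one from $K_{n-1}$ to $K_n$. It does not increase if $n$ is not a prime power, or if $n$ is a large prime in $\mc A$. By the prime number theorem in arithmetic progressions it is therefore at most $(1-\delta+o(1))\pi(X)$ for some $\delta>0$. This is a contradiction.
\end{proof}

We first prove the second assertion of the theorem. Under its hypothesis, a monomial $\prod_{p\nmid N}a(p)^{n_p}$ has absolute value $(\prod p^{n_p})^{k/2}e^{o(k)}$. By unique factorization, one monomial of any fixed polynomial $Q\neq0$ dominates all the others. So the sequence is generic, and \eqref{Eq:AlmostAll} follows from Lemma \ref{Lem:Generic}, \eqref{Eq:Simple} and \eqref{Eq:Valence}.

For the first assertion we use Serre's equidistribution theorem \cite[\S5]{Se}. It states that for distinct primes $p_1,\dots,p_j$, as $k+N\to\infty$ with $k$ even and $N$ prime to $p_1\cdots p_j$, the normalized joint eigenvalues of $T_{p_1},\dots,T_{p_j}$ on $S_k(\Gamma_0(N))$ equidistribute for an absolutely continuous measure on $[-2,2]^j$. For our levels, $|\mc H_k(N)|\gg\dim S_k(\Gamma_0(N))$ once $k+N$ is large.

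Suppose that \eqref{Eq:AlmostAll} fails for a proportion at least $\eta>0$ of the forms along some sequence $(k_i,N_i)$. We may assume that the $N_i$ are all equal or are distinct primes. Let $\mc P$ be the set of primes that divide only finitely many $N_i$.

For a fixed polynomial $Q\neq0$ in variables indexed by $\mc P$, the proportion of $f\in\mc H_{k_i}(N_i)$ with $Q((a(p))_p)=0$ tends to $0$. To see this, write the equation as $Q_i((\lambda(p))_p)=0$, where $Q_i$ has the same monomials as $Q$ and its largest coefficient has modulus one. Any subsequence has a further subsequence along which $Q_i\to Q_\infty\neq0$. For each $\delta>0$, the zeros of $Q_i$ in $[-2,2]^j$ then eventually lie in $\{|Q_\infty|\leq\delta\}$. The limiting measure of this set tends to $0$ with $\delta$.

There are countably many polynomials $Q$. A diagonal argument therefore produces a generic sequence of forms for which \eqref{Eq:AlmostAll} fails. Since $Z(f)\sim k\mu$ by \eqref{Eq:Valence}, this contradicts Lemma \ref{Lem:Generic} and \eqref{Eq:Simple}. \qed

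\subsection{Proof of Theorem \ref{Thm:Every}}
Let $M$ be squarefree and prime to $N$, and let $\Phi$ be the Wronskian of a basis of the span of the $f_g$. By Lemma \ref{Lem:Basis}, it is a non-zero holomorphic modular form of weight $D(k+D-1)$ on $\Gamma(NM)$. A change of basis multiplies it by a non-zero constant.

If $J$ is independent, we may take a basis that contains the $f_g$ with $g\in J$. Every entry in the column of $f_g$ vanishes at $z$ to order at least $\max(m_f(x_g)-D+1,0)$. Proposition \ref{Pro:Count} now gives
\begin{equation}\label{Eq:Wronskian}
\Delta_{D-1}(f)\leq\frac DB\,(k+D-1)\mu.
\end{equation}
For odd $N$ we take $M=2$, so that $D=3$ and $B=7/2$. This proves the first assertion. If $N$ is also squarefree, then \eqref{Eq:Valence} gives
$$2Z_d(f)\geq Z(f)-\Delta_2(f)\geq\Big(k-12-\frac67(k+2)\Big)\mu=\frac{k-96}{7}\,\mu.$$

For the last assertion we may assume that $j$ is large, since $\Delta_j(f)\leq k\mu$. Let $M$ be the product of the primes $p\leq\frac12\log j$ that do not divide $N$. Then $D\leq j$ by the prime number theorem, and $D/B\ll_N1/\log\log j$ by \eqref{Eq:BS} and Mertens' theorem. Since $\Delta_j(f)\leq\Delta_{D-1}(f)$, the result follows from \eqref{Eq:Wronskian}. \qed

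\section{Common zeros of two newforms}

Let $f=\sum a(n)q^n$ and $h=\sum b(n)q^n$ be newforms of the same level and of weights $k\leq\ell$. Let $G_{t,r}$ be the series \eqref{Eq:Series} formed with $b(n)$ in place of $a(n)$. We define generic sequences of pairs $(f,h)$ as in Section \ref{Sec:Generic}, using polynomials in both the $a(p)$ and the $b(p)$.

\begin{lem}\label{Lem:Pair}
Let $M$ be squarefree. For all but finitely many terms of a generic sequence of pairs, the $2D$ series $F_{t,r}$ and $G_{t,r}$ satisfy no non-trivial polynomial relation of degree at most $5\sqrt{2DS}$.
\end{lem}

\begin{proof}
Otherwise we obtain such a relation over an ultrapower $K$ of $\C$, in which the $a(p)$ and $b(p)$ with $p\in\mc P$ are algebraically independent over $\Q$. We follow the proof of Lemma \ref{Lem:Recursion}, with $G_{t,r}$ in place of $\vartheta_kF_{t,r}$. Choose $P$, $(t,r)$, $\Psi_0$ and $\Psi_1$ in the same way. Let $s$ be the least exponent occurring in $\Psi_0$ or $\Psi_1$, let $(\beta_0,\beta_1)\neq(0,0)$ be their coefficients at $q^s$, and choose $H$ and $\mc A$ as before. For large primes $p\in\mc A$, Taylor's formula gives
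$$P(\mathbf F^\flat)=-q^{tp}\big(a(p)\Psi_0+b(p)\Psi_1\big)+O(q^{t(p+H)}).$$
Let $K_n$ be the field generated by $\beta_0,\beta_1$, the coefficients of $P$, and the $a(m),b(m)$ with $m\leq n$. Comparing coefficients of $q^{tp+s}$ shows that $\beta_0a(p)+\beta_1b(p)\in K_{p-1}$.

Thus the transcendence degree of $K_n$ increases by at most one at these primes. It increases by at most two at the other prime powers, and not at all elsewhere. This contradicts the lower bound $2\pi(X)-O(1)$ for the transcendence degree of $K_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Common}]
Suppose that the inequality fails for a positive proportion of the pairs along some sequence of weights and levels. The diagonal argument of Section \ref{Sec:Generic}, applied with the product of the two limiting measures, gives a generic sequence of pairs for which it fails.

Let $M$ be a product of distinct primes of $\mc P$ with $S\geq2D$ and $13\sqrt{D/S}<\eps$. For all but finitely many of our pairs, $M$ is prime to $N$ and $a(p)b(p)\neq0$ for $p\mid M$. By \eqref{Eq:Relation}, for either form the $v_\alpha$ with $\alpha\neq0$ are then a basis of $V_p$, and $v_0$ is a non-zero multiple of their sum. Hence the spaces $V(f)$ and $V(h)$ attached to the two forms define the same independent subsets of $\mc S$.

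We apply Proposition \ref{Pro:Hypersurface} to $\mathrm{Sym}(V(f)\oplus V(h))$ as in the proof of Proposition \ref{Pro:Main}, and substitute $X_g\mapsto f_g$ and $Y_g\mapsto h_g$. This gives a modular form $\Phi$ of weight at most $5\sqrt{2DS}\,\ell$, which is non-zero by Lemmas \ref{Lem:Basis} and \ref{Lem:Pair}. It satisfies the hypothesis of Proposition \ref{Pro:Count} with $d=\min(m_f,m_h)$. By \eqref{Eq:BS} we obtain
$$\deg\min(m_f,m_h)\leq13\sqrt{D/S}\,\ell\mu<\eps\,\ell\mu,$$
which is a contradiction.
\end{proof}

\end{document}
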